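\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\rmG}{\mathrm{G}}
\newcommand{\rmP}{\mathrm{P}}
\newcommand{\rmS}{\mathrm{S}}
\newcommand{\g}[2]{\langle #1,#2\rangle}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{Isometric embeddings of symmetric spaces\\ below the dimension of the parallel ones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\sloppy
\maketitle

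\begin{abstract}
The projective spaces and the Grassmannian $\rmG_2^+(\R^{n+2})$ of oriented 2-planes have standard isometric embeddings with parallel second fundamental form into Euclidean spaces whose dimension is quadratic in $n$. We show that this order of growth is not the least possible. The round $\R\rmP^n$ has a smooth isometric embedding in dimension $O(n)$, and both $\C\rmP^n$ and $\rmG_2^+(\R^{n+2})$ have one in dimension $O(n^{13/7})$. Moreover, every Riemannian symmetric space of dimension $d$, compact or not, has local analytic isometric embeddings in dimension $O(d^{12/7})$.
\end{abstract}

\section{Introduction}
A submanifold is {\em parallel} if the covariant derivative of its second fundamental form vanishes. By a theorem of D.~Ferus~\cite{Fe}, the compact parallel submanifolds of Euclidean space are the standard embeddings of the symmetric R-spaces. This theorem is the model for the classification of parallel submanifolds in the rank-one spaces and, by T.~Jentsch~\cite{J}, in the Grassmannian $\rmG_2^+(\R^{n+2})$. The compact ones among these ambient spaces are symmetric R-spaces themselves. In particular, there are parallel embeddings
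\begin{equation}\label{eq:standard}
\R\rmP^n\subset\R^{n(n+3)/2},\qquad \C\rmP^n\subset\R^{n(n+2)},\qquad \rmG_2^+(\R^{n+2})\subset\R^{(n+1)(n+2)/2}.
\end{equation}

S.~Kobayashi~\cite{Ko} observed that the standard embeddings need fewer dimensions than the general theory provides. For an arbitrary Riemannian manifold of dimension $d$, both the local theorem of Janet and Cartan and the global theorem of J.~Nash~\cite{N2} use a number of dimensions quadratic in $d$. This raises the following question.

\begin{question}
What is the least dimension of a Euclidean space into which a given symmetric space embeds isometrically, globally or locally? Is it attained by the parallel embedding, if there is one?
\end{question}

Y.~Agaoka and E.~Kaneda have studied this problem in a long series of papers. They proved that the parallel embedding has the least dimension, even locally, for $\mathrm{Sp}(n)/\mathrm{U}(n)$, for $\mathrm{Sp}(n)$, and for the quaternionic and the Cayley projective plane~\cite{AK1,AK2,AK3}. For the series of small rank there is a wide gap. No open part of $\C\rmP^n$ embeds into $\R^{4n-3}$, and no open part of $\bbH\rmP^n$ into $\R^{8n-4}$, see~\cite{AK4}. The best upper bounds known to us are the quadratic ones given by the parallel embeddings. The same is true of the global problem for $\R\rmP^n$.

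In this article we show that quadratic growth is not necessary.

\begin{theorem}[Main Theorem]\label{th:main}
\begin{enumerate}
\item The round $\R\rmP^n$ has a $C^\infty$ isometric embedding into $\R^{122(2n+1)}$.
\item There is a constant $C$ such that, for all $n$, the space $\C\rmP^n$ with the Fubini--Study metric and the Grassmannian $\rmG_2^+(\R^{n+2})$ with its standard metric have $C^\infty$ isometric embeddings into $\R^N$ with $N\le C\,n^{13/7}$.
\end{enumerate}
In particular, none of the embeddings~\eqref{eq:standard} has the least dimension when $n$ is large.
\end{theorem}

The order of growth in~(a) is clearly optimal. For the local problem we can treat all symmetric spaces, including those of non-compact type. By a {\em Grassmannian factor} we mean a local de~Rham factor which is a real, complex or quaternionic Grassmannian or the dual of one.

\begin{theorem}\label{th:local}
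There is a constant $C$ such that every point of a Riemannian symmetric space $M$ of dimension $d$ has a neighbourhood with a real analytic isometric embedding into $\R^N$, where $N\le C\,d^{12/7}$. If $M$ has rank $r$, one can take $N\le C\,r^2d^{5/3}$. If $M$ has no Grassmannian factor, one can take $N\le C\,d^{1.19}$.
\end{theorem}

We do not determine the true order of growth for $\C\rmP^n$; Remark~\ref{re:hurwitz} relates it to a classical problem of Hurwitz. The global problem remains open for $\bbH\rmP^n$ and the other Grassmannians of bounded rank, since our argument uses that the Hopf fibration has an Abelian structure group.

\subsection{Overview}
All maps are smooth, and manifolds may have corners. A {\em quadratic differential} on $X$ is a section of $\mathrm{Sym}^2T^*X$. Products of 1-forms are symmetric products. A map $F:X\to\R^N$ {\em realizes} the quadratic differential $|dF|^2=\sum dF_i^2$. We often suppress pullbacks from the notation. The constants in $O(\cdot)$ are absolute. We use Nash's theorem~\cite{N2} in the following form: near any compact subset of an $m$-dimensional Riemannian manifold, the metric is realized by a map into $\R^{m(3m+11)/2}$.

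Our constants are large, but locally the parallel embedding is beaten already in small dimensions.

\begin{example}\label{ex:CP}
Parameterize an open part of $\C\rmP^n$ by $[\cos t\,u+\mathrm{i}\sin t\,w]$, where $u,w\in\R^{n+1}$ are orthonormal and $t>0$ is small. The metric is
\[
dt^2+\cos^2t\,|du|^2+\sin^2t\,|dw|^2-\sin^2 2t\,\g{u}{dw}^2 .
\]
Put $a=\cos t$, $b=2\cos t\sin^2t$, $e=\sin t\cos 2t$ and
\[
F=\Big(\tfrac1{\sqrt2}(a\,uu^T+b\,ww^T)+\psi(t)\,\mathrm{Id},\ e\,w\Big).
\]
Then $|dF|^2=\kappa\,dt^2+a^2|du|^2+(b^2+e^2)|dw|^2-2ab\g{u}{dw}^2$, where
\[
\kappa=\tfrac12(a'^2+b'^2)+e'^2+\sqrt2(a'+b')\psi'+(n+1)\psi'^2 .
\]
Since $\frac12(a'^2+b'^2)+e'^2=1-\frac92t^2+O(t^4)<1$, we can solve $\kappa=1$ for $\psi'$. Then $F$ is a local isometric embedding in dimension $(n+1)(n+4)/2$. This is less than $n(n+2)$ for all $n\ge3$.
\end{example}

The general construction has three ingredients, which are developed in Section~\ref{se:general}. First, an indefinite sum of squares of differentials can be traded for a definite one. The number of extra dimensions is governed by the number of non-linear operations needed to compute the functions involved (Proposition~\ref{p:program}). Second, the square of a 1-form $\sum_{i=1}^n x_i\,dy_i$ needs only $O(n^{5/3})$ dimensions in this sense (Theorem~\ref{th:square}). These two facts give Theorem~\ref{th:local}.

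The third ingredient concerns globalization. A partition of unity which trivializes the Hopf bundle has multiplicity at least $n+1$ somewhere, so naive patching multiplies the dimension by $n$. We instead split the metric into many summands and give each summand its own partition of unity. Their high multiplicities can be made to occur at different points. In Sections~\ref{se:RP} and~\ref{se:CP} this leads to the following result.

\begin{proposition}\label{p:immersions}
\begin{enumerate}
\item For $q\ge2$ there is an isometric immersion of $\R\rmP^{q-1}$ into $\R^{122q}$.
\item For $q=B^7$ with an integer $B\ge2$ there is an isometric immersion of $\C\rmP^{q-1}$ into $\R^{O(B^{13})}$.
\end{enumerate}
In both cases, a non-zero multiple of the map $[z]\mapsto(|z^1|^2,\dots,|z^q|^2)$, $|z|=1$, occurs among the components.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Projective subspaces are totally geodesic, and an injective immersion of a compact manifold is an embedding. Hence it suffices to restrict these immersions to an $(n+1)$-dimensional linear subspace whose vectors are determined, up to a scalar factor, by the moduli of their coordinates.

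In the real case, let $q=2n+1$ and take the values of the polynomials of degree at most $n$ at $q$ distinct points. If $f^2$ and $\tilde f^2$ agree at these points, then $f=\pm\tilde f$. In the complex case, such a subspace exists whenever $q\ge4n+2$, by a result of Balan, Casazza and Edidin~\cite{BCE}. We take the least seventh power with this property. Finally, $\rmG_2^+(\R^{n+2})$ is homothetic to the complex quadric in $\C\rmP^{n+1}$.
\end{proof}

\begin{remark}\label{re:hurwitz}
Let $h$ be the second fundamental form of a local isometric embedding of $\C\rmP^{2l}$ with codimension $r$. For $x\in\C^l\times0$ and $y\in0\times\C^l$, the equation of Gau{\ss} gives
\[
2\,|x|^2|y|^2=\g{h(x,y)}{h(\mathrm{i}x,\mathrm{i}y)}-\g{h(x,\mathrm{i}y)}{h(\mathrm{i}x,y)} .
\]
So the product of two sums of $2l$ squares is a sum of $4r$ squares of bilinear forms with complex coefficients. Finding the shortest such formula is Hurwitz's problem. The best bound known to us is $O(l^{1.62})$, due to P.~Hrube\v{s}~\cite{Hr}. Thus a substantial improvement of our exponent $5/3$ would also improve that bound. Hrube\v{s}'s theorem suggested Theorem~\ref{th:square}, although we use neither his formula nor its proof.
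\end{remark}

\section{Realization of quadratic differentials}\label{se:general}

\subsection{Programs}
The following is a variant of the straight-line programs of algebraic complexity theory~\cite{BCS}. Linear operations are free of charge.

\begin{definition}
Let functions $x=(x_1,\dots,x_d)$ on $X$ be given, called the {\em inputs}. A {\em program} with $s$ steps is a sequence of functions $u_j=\varphi_j(\ell_j)$, $j=1,\dots,s$. Here $\ell_j$ is a linear combination of $1,x_1,\dots,x_d,u_1,\dots,u_{j-1}$, and $\varphi_j$ is smooth on an open interval containing $\ell_j(X)$.

The program {\em computes} all linear combinations of $1,x_i,u_j$. It also computes all quadratic differentials $Q(dx,du)$, where $Q$ is a quadratic form on $\R^{d+s}$ of any signature. A quadratic differential has {\em cost} at most $s$ if it is of the form
\begin{equation}\label{eq:cost}
\sigma=|d\Phi|^2+Q(dx,du),
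\end{equation}
where $\Phi:X\to\R^s$ is any map and $u$ is a program with at most $s$ steps.
\end{definition}

Cost is subadditive. A product of two computed functions takes two more steps, since $4ff'=(f+f')^2-(f-f')^2$. If $c,f,f'$ are computed, then $c\,df\,df'$ takes $O(1)$ more steps. This follows by polarization from
\begin{equation}\label{eq:coefficient}
c\,df^2=df\,d(cf)-\tfrac12\,dc\,d(f^2).
\end{equation}

\begin{proposition}\label{p:program}
Let $\sigma$ be given by~\eqref{eq:cost}.
\begin{enumerate}
\item Suppose that $x$ is a coordinate system at $p$, that $\sigma_p$ is positive definite and that $d\Phi_p=0$. Then $\sigma$ is realized near $p$ by a map into $\R^{d+3s}$. This map is analytic in $x$ if $\Phi$ and the $\varph_j$ are analytic.
\item If $X$ is compact, then for some $\lambda>0$ the quadratic differential $\sigma+\lambda|dx|^2$ is realized by a map $X\to\R^{d+3s}$.
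\end{enumerate}
\end{proposition}
\begin{proof}
If $c>\varphi_j'^2$ on an interval containing the relevant values of $\ell_j$, let $v_j$ be a primitive of $(c-\varphi_j'^2)^{1/2}$ evaluated at $\ell_j$. Then
\begin{equation}\label{eq:relation}
(du_j^2-c\,d\ell_j^2)+dv_j^2=0 .
\end{equation}
We regard the bracket as a quadratic form in $d+s$ independent variables $dx,du$. A positive semidefinite form in these variables is realized by $d+s$ linear combinations of the $x_i,u_j$.

For~(a), subtract linear functions from the $\varphi_j$ so that $\varphi_j'(\ell_j(p))=0$. This does not change what is computed at any step. Now $du_p=0$, so $Q(\cdot,0)$ is positive definite. Hence $Q+\lambda|du|^2$ is positive definite for large $\lambda$, and so is
\[
Q':=Q+\lambda\sum_j(du_j^2-c\,d\ell_j^2)
\]
for sufficiently small $c>0$. Near $p$ the functions $v_j$ exist, and $\sigma=|d\Phi|^2+Q'(dx,du)+\lambda|dv|^2$.

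For~(b), choose $c$ so large that all $v_j$ exist on $X$. Consider
\[
Q':=Q+\sum_j\lambda_j(du_j^2-c\,d\ell_j^2)+\lambda|dx|^2 .
\]
Let $E_j\subset\R^{d+s}$ be the subspace $dx=du_1=\dots=du_{j-1}=0$. On $E_j$, the $j$-th bracket equals $du_j^2$, and the earlier brackets and $|dx|^2$ vanish. We can therefore choose $\lambda_s,\lambda_{s-1},\dots,\lambda_1,\lambda>0$, in this order, such that $Q'$ becomes positive definite on $E_s,E_{s-1},\dots,E_1,\R^{d+s}$. By~\eqref{eq:relation},
$\sigma+\lambda|dx|^2=|d\Phi|^2+Q'(dx,du)+\sum\lambda_j\,dv_j^2$.
\end{proof}

\subsection{The square of a 1-form}
Let $R(a,b,c)$ be the real tensor rank of the multiplication of $a\times b$ by $b\times c$ matrices. Such a product is computed in $2R(a,b,c)$ steps. The function $R$ is monotone, submultiplicative and symmetric in its arguments~\cite{BCS}. By results of Coppersmith and Winograd~\cite{CW} and of Le~Gall~\cite{LG}, respectively,
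\begin{equation}\label{eq:MM}
R(t,t,t)=O(t^{2.38}),\qquad R(t,\lceil t^{0.3}\rceil,t)=O(t^{2.002}).
\end{equation}
We put $\gamma:=1.666<5/3$.

\begin{lemma}\label{le:sum}
For $S\subset[m]:=\{1,\dots,m\}$ let $a\le b$ be the two numbers $|S|$ and $m-|S|$, and put $R_S:=R(2^b,2^a,2^b)$. Then $\sum_SR_S=O(2^{(2\gamma-1)m})$.
\end{lemma}
\begin{proof}
If $a\le0.3\,b$, then $R_S=O(2^{2.002b})$. Otherwise write $a=0.3s+t$ and $b=s+t$ with $s,t\ge0$. Submultiplicativity gives $R_S=O(2^{2.002s+2.38t})=O(2^{1.84b+0.54a})$. By the binomial theorem,
\[
\sum_SR_S=O\big((2^{2.002}+1)^m+(2^{1.84}+2^{0.54})^m\big).
\]
Both bases are smaller than $5.035<2^{2.332}$.
\end{proof}

\begin{theorem}\label{th:square}
Take the coordinates $x,y$ of $\R^n\times\R^n$ as inputs. Then $\g{x}{dy}^2$ and $-\g{x}{dy}^2$ both have cost $O(n^\gamma)$. In~\eqref{eq:cost}, the map $\Phi$ can be chosen bilinear, and all steps can be chosen to be squarings.
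\end{theorem}
\begin{proof}
We may assume that $n=2^m$ with $m\ge2$, and identify $\R^n$ with $V:=(\R^2)^{\otimes m}$. For $S\subset[m]$, let $P_S$ be the orthogonal involution of $V\otimes V$ which interchanges the tensor factors indexed by $S$ in the two copies of $V$. Then $S\mapsto P_S$ is a representation of the group $\mathbb{F}_2^m$ of subsets of $[m]$, and $\trace P_S=4^m2^{-|S|}$. Put
\[
E_S:=\g{P_S\,d(x\otimes y)}{d(x\otimes y)} .
\]

First, we claim that $E_S$ is computed in $O(R_S)$ steps. Regard the elements of $V$ as matrices whose columns are indexed by the factors in $S$ and whose rows are indexed by the other factors. Then
\begin{align*}
T(v_1,v_2,v_3,v_4)&:=\g{P_S(v_1\otimes v_2)}{v_3\otimes v_4}\\
&\;=\g{v_1v_4^T}{v_3v_2^T}=\g{v_1^Tv_3}{v_4^Tv_2}.
\end{align*}
Let $T_{ij}$ be the quadratic differential obtained from $T(x,y,x,y)$ by applying $d$ to the $i$-th and the $j$-th argument. The three expressions for $T$ give
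\begin{align*}
E_S&=T_{13}+T_{14}+T_{23}+T_{24},\\
|d(xy^T)|^2&=T_{12}+T_{13}+T_{24}+T_{34},\\
\g{d(x^Tx)}{d(y^Ty)}&=T_{12}+T_{14}+T_{23}+T_{34}.
\end{align*}
The sum of these is $2\sum_{i<j}T_{ij}$, the Hessian of $T(x,y,x,y)=|xy^T|^2$. The gradient of this function is $2(xy^Ty,\,yx^Tx)$. Hence
\[
E_S=2\g{dx}{d(xy^Ty)}+2\g{dy}{d(yx^Tx)}-|d(xy^T)|^2-\g{d(x^Tx)}{d(y^Ty)} .
\]
Each matrix product occurring here has rank at most $R_S$. This proves the claim.

Second, we consider the two extreme subsets. With $f:=\g xy$,
\begin{align*}
E_\emptyset&=|y|^2|dx|^2+|x|^2|dy|^2+\tfrac12\,d(|x|^2)\,d(|y|^2),\\
E_{[m]}-2\g x{dy}^2&=df^2-2\,df\,\g x{dy}+2f\g{dx}{dy} .
\end{align*}
By~\eqref{eq:coefficient}, both right hand sides are computed in $O(n)$ steps.

Now let $\Gamma\subset\mathbb{F}_2^m$ be a subgroup of order $2^k$ which contains $[m]$, and put $\Gamma':=\Gamma\setminus\{\emptyset,[m]\}$. Choose a character $\chi:\Gamma\to\{\pm1\}$ for which $\chi([m])$ is the desired sign. Then $\Pi:=2^{-k}\sum_{S\in\Gamma}\chi(S)P_S$ is an orthogonal projection, and therefore
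\[
\chi([m])\,E_{[m]}=2^k\,|d\,\Pi(x\otimes y)|^2-E_\emptyset-\sum_{S\in\Gamma'}\chi(S)E_S .
\]
We take for $\Phi$ a multiple of $\Pi(x\otimes y)$, which has $\trace\Pi$ components. Up to a constant factor, the cost of $\chi([m])\g x{dy}^2$ is thus at most
\begin{equation}\label{eq:total}
n+2^{2m-k}+\sum_{S\in\Gamma'}\big(2^{2m-k-|S|}+R_S\big).
\end{equation}
Choose $\Gamma$ uniformly at random. Each $S\ne\emptyset,[m]$ belongs to $\Gamma$ with probability $(2^k-2)/(2^m-2)\le2^{k-m}$. By Lemma~\ref{le:sum}, the mean value of~\eqref{eq:total} is
\[
O\big(2^{2m-k}+3^m+2^{k+(2\gamma-2)m}\big).
\]
For $k=\lceil(2-\gamma)m\rceil$ this is $O(2^{\gamma m})$, because $3<2^\gamma$.
\end{proof}

We may substitute computed functions for $x$ and $y$. The sum and the difference of $\g x{dy}$ and $\g{x'}{dy'}$ are forms of the same kind with $2n$ terms. So by polarization, the product of these two 1-forms also has cost $O(n^\gamma)$.

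\begin{remark}
Fast matrix multiplication serves only to improve the exponent. The trivial bound $R(a,b,c)\le abc$ gives $\sum_SR_S\le2\cdot6^m$, and hence Theorem~\ref{th:square} with $\frac12\log_212<1.8$ in place of $\gamma$.
\end{remark}

\subsection{Patching with few colours}
We say that a finite family of functions {\em has $c$ colours} if it can be divided into $c$ subfamilies, each with pairwise disjoint supports. The next lemma uses the spirals of Nash~\cite{N1}.

\begin{lemma}\label{le:patch}
Let $(\phi_\alpha)$ be a family of functions on $X$ with $c$ colours, and let $F_\alpha$ be maps into $\R^r$ defined near $\supp\phi_\alpha$. Then for every $\varepsilon>0$,
\[
\sum_\alpha\phi_\alpha^2|dF_\alpha|^2+\varepsilon\sum_\alpha(d\phi_\alpha)^2
\]
is realized by a map $X\to\R^{2cr}$.
\end{lemma}
\begin{proof}
Let $\iota:\R^r\to\R^{2r}$ be the isometric immersion onto a product of circles of radius $\sqrt{\varepsilon/r}$. Since $|\iota|^2=\varepsilon$, the map $\phi_\alpha\cdot(\iota\circ F_\alpha)$ realizes $\phi_\alpha^2|dF_\alpha|^2+\varepsilon(d\phi_\alpha)^2$. Add these maps within each colour, and use orthogonal target spaces for different colours.
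\end{proof}

We obtain colourings by viewing a probability vector as a subdivision of an interval, a device familiar from the Hobby--Rice theorem. Let $\Delta\subset\R^K$ be the simplex of probability vectors.

\begin{lemma}\label{le:colour}
Let $\nu\in\{1,2\}$. There are functions $\phi_\alpha(p^1,\dots,p^\nu)$, smooth near $\Delta^\nu$ and indexed by $\alpha=(j,b_1,\dots,b_\nu)\in[K]^{\nu+1}$, with the following properties on $\Delta^\nu$.
\begin{enumerate}
\item For each $j$ we have $\sum_{b_1,\dots,b_\nu}\phi_\alpha^2=1$.
\item On $\supp\phi_\alpha$ we have $p^i_{b_i}\ge1/(3K^2)$ for $i=1,\dots,\nu$.
\item The family has $3K$ colours and is computed from the $p^i_b$ in $O(K^3)$ steps.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $p^0:=(1/K,\dots,1/K)$, $b_0:=j$ and $s^i_b:=p^i_1+\dots+p^i_b$. For each $i$, the intervals $J^i_b:=[s^i_{b-1},s^i_b]$ subdivide $[0,1]$. Choose a smooth function $\chi\ge0$ whose zero set is $(-\infty,1/(3K^2)]$, and put
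\[
\psi_\alpha:=\prod_{i,i'=0}^\nu\chi\big(s^i_{b_i}-s^{i'}_{b_{i'}-1}\big).
\]
Then $\psi_\alpha>0$ exactly if $J_\alpha:=\bigcap_iJ^i_{b_i}$ is longer than $1/(3K^2)$. The other subdivisions cut $J^0_j$ into fewer than $2K$ pieces. So at each point and for each $j$, some $\psi_\alpha$ is positive, and we can normalize to obtain~(a). Property~(b) and the number of steps are clear.

Suppose that a point lies in the supports of $\phi_\alpha$ and $\phi_\beta$, where $\alpha\ne\beta$. Then $J_\alpha$ and $J_\beta$ are non-degenerate intervals with disjoint interiors. If $J_\alpha$ is the left one, then $\alpha\le\beta$ in each component. Hence the sum of the components of the index is a colouring.
\end{proof}

\subsection{The difference of two connections}
Let $P\to M$ and $P'\to M'$ be principal circle bundles with connection forms $\theta$ and $\theta'$. These are real invariant 1-forms with value $1$ on the generator of the action. The difference $\theta-\theta'$ descends to the quotient $(P\times P')/\rmS^1$ by the diagonal action. Our aim is to realize its square up to errors which live on $M$ and on $M'$ separately.

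We begin with a model case in which the errors may be large. Consider
\[
Y:=\rmS^{2q-1}\times[-1,1]^q\times[-1,1]^q,\qquad\Theta:=\Im(z^*dz)+\g u{dv},
\]
where $(z,u,v)\in Y$ and the circle acts on $z\in\C^q$. Put $\bar Y:=Y/\rmS^1$. Primes refer to a second copy.

\begin{lemma}\label{le:model}
Let $q=K^6$. There is a quadratic differential $\sigma$ on $\bar Y$ such that $(\Theta-\Theta')^2+\sigma+\sigma'$ is realized by a map $(Y\times Y')/\rmS^1\to\R^{O(K^{11})}$.
\end{lemma}
\begin{proof}
Put $l:=K^5$, divide $z$ into blocks $z_1,\dots,z_K\in\C^l$ and set $p_b:=|z_b|^2$. Where $p_b>0$ we have the connection $\theta_b:=\Im(z_b^*dz_b)/p_b$. Let $\kappa_b$ be a function of $p_b$ which vanishes near $0$ and equals $1$ for $p_b\ge1/(4K^2)$.

Choose an immersion $y:\bar Y\to\R^{6q}$ by Whitney's theorem. Then there are maps $a_b:\bar Y\to\R^{6q}$ with
\[
\kappa_b(\Theta-\theta_b)=\g{a_b}{dy}.
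\]
Further, let $V_b:=\kappa_bz_bz_b^*/p_b$, a map from $\bar Y$ into the Hermitian $l\times l$ matrices. As inputs we take the components of $p_b,y,a_b,V_b$ and of their primed copies. Their number is $O(Kq+Kl^2)=O(K^{11})$.

First, we write $\vartheta:=\Theta-\Theta'$ as a mean of 1-forms which depend on few variables. Let $\phi_\alpha(p,p')$, $\alpha=(j,b,c)$, be given by Lemma~\ref{le:colour}. The weights $w_\alpha:=\phi_\alpha^2/K$ have sum $1$. Put $\mathbf y:=(y,y')\in\R^{12q}$. Near $\supp\phi_\alpha$ we have
\begin{equation}\label{eq:difference}
\vartheta-(\theta_b-\theta'_c)=\g{(a_b,-a'_c)}{d\mathbf y}.
\end{equation}
Set $U:=\sum_\alpha w_\alpha\,(a_b,-a'_c)$. Divide the coordinates of $\R^{12q}$ into $K$ groups of size $12l$, and let $U_j$ and $\mathbf y_j$ be the orthogonal projections of $U$ and $\mathbf y$ to the $j$-th group. Define
\[
\omega_\alpha:=\theta_b-\theta'_c+K\g{U_j}{d\mathbf y_j}.
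\]
By~\eqref{eq:difference} and Lemma~\ref{le:colour}~(a), $\sum w_\alpha\omega_\alpha=\vartheta$. Therefore
\begin{equation}\label{eq:variance}
\sum_\alpha w_\alpha\omega_\alpha^2=\vartheta^2+\sum_\alpha w_\alpha(\omega_\alpha-\vartheta)^2 .
\end{equation}

Second, we realize the left hand side up to an error. Near $\supp\phi_\alpha$, consider the map
\[
\big([z_b/|z_b|,\,z'_c/|z'_c|],\ U_j,\ \mathbf y_j\big)\in(\rmS^{2l-1}\times\rmS^{2l-1})/\rmS^1\times\R^{24l}.
\]
The quadratic differential
\[
\omega_\alpha^2+|dV_b|^2+|dV'_c|^2+|dU_j|^2+|d\mathbf y_j|^2
\]
is the pullback of a Riemannian metric under this map. Indeed, the last four terms give a metric on $\C\rmP^{l-1}\times\C\rmP^{l-1}\times\R^{24l}$, and $\omega_\alpha$ does not vanish on the remaining circle. By Nash's theorem, it is realized in dimension $O(l^2)$. So Lemma~\ref{le:patch} and~\eqref{eq:variance} show that $\vartheta^2+E$ is realized in dimension $O(Kl^2)$, where
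\begin{align*}
E:={}&\sum_\alpha w_\alpha(\omega_\alpha-\vartheta)^2\\
&+\sum_\alpha w_\alpha\big(|dV_b|^2+|dV'_c|^2\big)+\frac1K\big(|dU|^2+|d\mathbf y|^2\big)+\sum_\alpha(d\phi_\alpha)^2 .
\end{align*}

Third, we claim that $-E$ has cost $O(K^{11})$. The functions $\phi_\alpha$ and $w_\alpha$ take $O(K^3)$ steps. Collecting the terms with equal $b$, and those with equal $c$, we compute $U$ in $O(Kq)$ steps. In the same way, by~\eqref{eq:coefficient}, the second line of $E$ takes $O(Kl^2)$ further steps.

For the first line, let $e_1,\dots,e_{3K}$ be the $\R^{12q}$-valued functions $(a_b,0)$, $(0,a'_c)$ and $U_j$. By~\eqref{eq:difference}, $\omega_\alpha-\vartheta$ agrees on $\supp\phi_\alpha$ with a constant linear combination of the forms $\g{e_i}{d\mathbf y}$. Thus the first line of $E$ equals
\[
\sum_{i=1}^{3K}\g{e_i}{d\mathbf y}\,\g{\tilde e_i}{d\mathbf y},\qquad\tilde e_i:=\sum_{k=1}^{3K}c_{ik}e_k,
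\]
where the $c_{ik}$ are linear combinations of the $w_\alpha$. The $\tilde e_i$ take $O(K^2q)$ steps. By Theorem~\ref{th:square}, the negatives of the $3K$ products then cost $O(Kq^{5/3})=O(K^{11})$. This proves the claim.

By Proposition~\ref{p:program}~(b), $-E+\lambda|dx|^2$ is realized in dimension $O(K^{11})$ for some $\lambda$, where $x$ is the list of inputs. By the choice of the inputs, $\lambda|dx|^2$ has the form $\sigma+\sigma'$. Adding this to $\vartheta^2+E$ finishes the proof.
\end{proof}

We now make the errors small by mapping high powers of the given bundles into the model. The maps are modelled on those of Narasimhan and Ramanan~\cite{NR}.

\begin{proposition}\label{p:pair}
Let $(P,\theta)$ and $(P',\theta')$ be circle bundles with connection over Riemannian manifolds $M$ and $M'$ of dimension at most $m$. Let $D\subset M$ and $D'\subset M'$ be compact and $\varepsilon>0$. Then there is a map $F$ into $\R^{O(m^{11/6})}$, defined on the part of $(P\times P')/\rmS^1$ over a neighbourhood of $D\times D'$, such that
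\[
|dF|^2=(\theta-\theta')^2+\tau+\tau'.
\]
Here $\tau$ and $\tau'$ are quadratic differentials defined near $D$ in $M$ and near $D'$ in $M'$, of norm less than $\varepsilon$ on $D$ and $D'$, respectively.
\end{proposition}
\begin{proof}
Let $q$ be the least sixth power with $q\ge4m$. Fix an immersion $x:M\to\R^{2m}$ and let $\eta>0$. Each point of $M$ has a neighbourhood over which $P$ has an angle coordinate $t$ such that $\theta-dt=\sum b_i\,dx_i$ with smooth functions $|b_i|<\eta$. Indeed, we may arrange that $\theta-dt$ vanishes at the given point.

Since $\dim M\le m$, the set $D$ is covered by open sets $O_0,\dots,O_m$, each of which is a disjoint union of open subsets of such neighbourhoods. So we have an angle coordinate $t_c$ with the above property over each $O_c$. Choose functions $\phi_c$ supported in $O_c$ with $\sum\phi_c^2=1$ near $D$. There,
\[
\theta-\sum_c\phi_c^2\,dt_c=\sum_ib_i\,dx_i\quad\text{with}\quad|b_i|<\eta .
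\]
For a positive integer $N$, define a map $s=(z,u,v)$ into $Y$ by
\begin{gather*}
z:=\big(\phi_c\,e^{\mathrm{i}Nt_c}\big)_c\,,\qquad v:=\big(\sin\eta Nx_i,\ \cos\eta Nx_i\big)_i\,,\\
u:=\eta^{-1}\big(b_i\cos\eta Nx_i,\ -b_i\sin\eta Nx_i\big)_i\,,
\end{gather*}
filled up with zeros. Then $s^*\Theta=N\theta$, and $s$ is equivariant with respect to the $N$-th power map of $\rmS^1$.

On the $\theta$-horizontal lifts of unit vectors, $|dt_c|$ is at most a constant times $\eta$. Hence the induced map $\bar s$ into $\bar Y$ satisfies $|d\bar s|\le C\eta N+C_\eta$ on $D$. Here $C$ depends neither on $\eta$ nor on $N$, and $C_\eta$ does not depend on $N$.

Construct $s'$ for $P'$ with the same $\eta$ and $N$. Compose the map of Lemma~\ref{le:model} with $s\times s'$ and divide by $N$. The result realizes
\[
(\theta-\theta')^2+N^{-2}\,\bar s^*\sigma+N^{-2}\,\bar s'^*\sigma .
\]
It remains to choose first $\eta$ small and then $N$ large.
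\end{proof}

\section{Embeddings of symmetric spaces}

\subsection{Local embeddings}
Let $1\le k\le n$. In the usual chart $X\in\R^{n\times k}$, the metrics of the Grassmannian $\rmG_k(\R^{k+n})$ and of its dual are
\[
g=\trace\big((1+\epsilon X^TX)^{-1}\,dX^T\,(1+\epsilon XX^T)^{-1}\,dX\big),
\]
with $\epsilon=1$ and $\epsilon=-1$, respectively.

\begin{lemma}\label{le:grass}
Near $X=0$, the metric $g$ is realized analytically in dimension $O(k^2n^\gamma)$, and also in dimension $O((kn)^{12/7})$. If $k=n$, it is realized analytically in dimension $O(n^{2.38})$.
\end{lemma}
\begin{proof}
Put $A:=(1+\epsilon X^TX)^{-1}$ and $Z:=AX^T$. Near $0$, these matrices are computed from $X$ in $O(nk^2)$ steps, by ordinary multiplication and by elimination without pivoting. We have $(1+\epsilon XX^T)^{-1}=1-\epsilon XZ$ and
\[
dZ=A\,dX^T(1-\epsilon XZ)-\epsilon\,Z\,dX\,Z .
\]
If $z_a$ are the rows of $Z$ and $x_a$ are the columns of $X$, it follows that
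\begin{equation}\label{eq:grass}
g=\trace(dZ\,dX)+\epsilon\sum_{a,b=1}^k\g{z_a}{dx_b}\g{z_b}{dx_a}.
\end{equation}
By Theorem~\ref{th:square}, $g$ has cost $O(k^2n^\gamma)$. The map $\Phi$ in~\eqref{eq:cost} is bilinear in $(Z,X)$, so its differential vanishes at $0$. Proposition~\ref{p:program}~(a) gives the first bound. For $k\le n^{0.169}$ we have $k^2n^\gamma\le(kn)^{12/7}$, which gives the second bound in this case.

For larger $k$ we use the projection
\[
P:=\begin{pmatrix}1\\X\end{pmatrix}\begin{pmatrix}A&\epsilon Z\end{pmatrix}=\begin{pmatrix}A&\epsilon Z\\Z^T&\epsilon XZ\end{pmatrix}.
\]
The product of its two factors in the reverse order is the identity. Using this and~\eqref{eq:grass}, one obtains $g=\frac\epsilon2\trace(dP\,dP)$. So $g$ is computed in $O(nk^2+R(n,k,n))$ steps. Here $nk^2\le(kn)^{3/2}$. For $k>n^{0.169}$, splitting the inner index into blocks of size about $n^{0.169}$ and using~\eqref{eq:MM} gives
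\[
R(n,k,n)=O(k\,n^{1.833})=O((kn)^{12/7}).
\]
If $k=n$, then $P$ is computed in $O(n^{2.38})$ steps, because Strassen's recursive block inversion~\cite{St} applies near the identity matrix. In both cases, Proposition~\ref{p:program}~(a) applies with $\Phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
The three bounds are superadditive with respect to Riemannian products, and they do not depend on the scale of the metric. So we may assume that $M$ is irreducible and not flat. The finitely many exceptional spaces are covered by the theorem of Janet and Cartan.

For the classical spaces we use totally geodesic inclusions. We describe them in the compact case; their Lie triple systems give the corresponding inclusions for the duals. The induced metric is invariant, and hence is a multiple of the metric of $M$.

The Grassmannian of $k$-planes over a field of real dimension $f\in\{1,2,4\}$ lies in $\rmG_{fk}(\R^{fk+fn})$. Here $k\le n$ is its rank and $d=fkn$. So the first two bounds of Lemma~\ref{le:grass} apply.

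Each remaining classical space lies locally in a group $\mathrm{SO}(n)$ with $n^2=O(d)$, by means of the Cartan embedding. Further, $\mathrm{SO}(n)$ lies in $\rmG_n(\R^{2n})$ by taking graphs. The last bound of Lemma~\ref{le:grass} gives the dimension $O(d^{1.19})$.
\end{proof}

\subsection{The real projective space}\label{se:RP}
Here we give each coordinate its own partition of unity. The partitions are chosen such that the total patching error is a sum of $q$ terms, each depending on only three variables.

\begin{proof}[Proof of Proposition~\ref{p:immersions}~(a)]
Let $x\in\rmS^{q-1}$. Choose an even function $\chi:\R\to[0,1]$ which vanishes near $0$ and equals $1$ for $|t|\ge q^{-1/2}$. Put
\[
t_b:=\chi(x_b)^2,\qquad A_b:=t_1+\dots+t_b,\qquad A:=A_q\ge1 .
\]
The intervals $J_b:=[A_{b-1}/A,A_b/A]$ subdivide $[0,1]$. The maps $y_b:=(x_b,A_b,A)$ take values in the box $D:=[-1,1]\times[0,q]\times[1,q]$.

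For $j\in[q]$, let $\mu_j$ be a probability density of the form $c\exp(-1/((t-\alpha)(\beta-t)))$, supported in an interval $[\alpha,\beta]\subset((j-1)/q,j/q)$. Define functions on $\R\rmP^{q-1}$ by
\[
\phi_{jb}:=\Big(\int_{J_b}\mu_j\Big)^{1/2}=\frac{\chi(x_b)}{\sqrt A}\,\sqrt{h_j(A_{b-1}/A,\,A_b/A)}\,,
\]
where $h_j(a,a'):=\int_0^1\mu_j(a+t(a'-a))\,dt$.

The function $\sqrt{h_j}$ is smooth. Indeed, for each $0<\delta<1$, every derivative of $\mu_j$ is bounded by a multiple of $\mu_j^{1-\delta}$. By Jensen's inequality, every partial derivative of $h_j$ is bounded by a multiple of $h_j^{1-\delta}$. Hence, where $h_j>0$, every partial derivative of $\sqrt{h_j}$ is bounded by a multiple of $h_j^{1/4}$. Since $h_j$ vanishes to infinite order on its zero set, smoothness follows.

Therefore $\phi_{jb}=f_j\circ y_b$, where $f_j$ is smooth near $D$, is even in the first variable and does not depend on $b$. With $\tau:=\sum_j(df_j)^2$ we have
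\begin{equation}\label{eq:tau}
\sum_b\phi_{jb}^2=1,\qquad\sum_{j,b}(d\phi_{jb})^2=\sum_by_b^*\tau .
\end{equation}
On $\supp\phi_{jb}$ we have $x_b\ne0$, and $J_b$ meets $\supp\mu_j$. So if the supports of $\phi_{jb}$ and $\phi_{j'b'}$ intersect and $j<j'$, then $b\le b'$. Thus $j+b$ is a colouring with fewer than $2q$ colours.

Next we split the metric. By the Cauchy--Schwarz inequality, $2q^2\sum dt_b^2-\sum_b(dA_b^2+dA^2)$ is a positive semidefinite form in the $dt_b$ with constant coefficients. So it is realized by a map $H:\R\rmP^{q-1}\to\R^q$. Put $F_0:=\sqrt\delta\,(H,x_1^2,\dots,x_q^2)$. In coordinates $(\xi_1,\xi_2,\xi_3)$ near $D$, let
\[
\sigma:=d\xi_1^2-\delta\Big(2q^2\big(d(\chi(\xi_1)^2)\big)^2+\big(d(\xi_1^2)\big)^2\Big)+\delta\,(d\xi_2^2+d\xi_3^2).
\]
Then $|dx|^2=|dF_0|^2+\sum_jy_j^*\sigma$. We choose first $\delta>0$ and then $\varepsilon>0$ so small that $\sigma-\varepsilon\tau$ is positive definite on $D$. By Nash's theorem, it is realized near $D$ by a map $G$ into $\R^{30}$.

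On the open set $\{x_b\ne0\}$ of $\R\rmP^{q-1}$, define $F_{jb}$ by evaluating $G\circ y_j$ at the representative with $x_b>0$. Since $\sigma-\varepsilon\tau$ is invariant under $\xi_1\mapsto-\xi_1$, the quadratic differential $y_j^*(\sigma-\varepsilon\tau)$ descends to $\R\rmP^{q-1}$, and $F_{jb}$ realizes it for every $b$. By Lemma~\ref{le:patch} and~\eqref{eq:tau}, there is a map $F_1$ into $\R^{120q}$ with
\[
|dF_1|^2=\sum_jy_j^*(\sigma-\varepsilon\tau)+\varepsilon\sum_by_b^*\tau=\sum_jy_j^*\sigma .
\]
Then $(F_0,F_1)$ is the required immersion.
\end{proof}

\subsection{The complex projective space}\label{se:CP}
We write the Fubini--Study metric as a sum of metrics on manifolds of smaller dimension and of squares of differences of connections. The latter are realized by Proposition~\ref{p:pair}, and the former absorb the errors.

\begin{proof}[Proof of Proposition~\ref{p:immersions}~(b)]
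Put $l:=B^6$, divide $z\in\rmS^{2q-1}$ into blocks $z_1,\dots,z_B\in\C^l$ and set $p_b:=|z_b|^2$. With $\theta:=\Im(z^*dz)$ and $\nabla z_b:=dz_b-\mathrm{i}\theta z_b$, the metric is $g=\sum_b|\nabla z_b|^2$.

Let $\phi_\alpha(p)$, $\alpha=(j,b)$, be given by Lemma~\ref{le:colour} with $K=B$ and $\nu=1$. Note that $\sum_\alpha\phi_\alpha^2=B$. Put $\delta:=1/(2B)$ and $\lambda_j:=1-\delta\sum_i\phi_{(i,j)}^2\ge1/2$. Then
\begin{equation}\label{eq:split}
g=\sum_{\alpha=(j,b)}\phi_\alpha^2\big(\lambda_j|\nabla z_j|^2+\delta|\nabla z_b|^2\big).
\end{equation}

\smallskip\noindent{\em Decomposition of the metric.}
Let $\Omega$ be a small neighbourhood of $\Delta$ in $\R^B$. Consider the circle bundle
\[
P_\alpha:=\big((\C^l\times\C^l)\setminus\{0\}\big)\times\Omega\ \longrightarrow\ M_\alpha:=P_\alpha/\rmS^1,
\]
with coordinates $(\zeta,\zeta',p)$ on $P_\alpha$. We have $\dim M_\alpha\le5l$. The equivariant map $z\mapsto(z_j,z_b,p)$ induces a map into $M_\alpha$, defined near $\supp\phi_\alpha\subset\C\rmP^{q-1}$. Let $D_\alpha\subset M_\alpha$ be the compact image of this support. On $P_\alpha$ put
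\begin{align*}
h_\alpha&:=\lambda_j|\zeta|^2+\delta|\zeta'|^2,\\
\theta_\alpha&:=h_\alpha^{-1}\Im\big(\lambda_j\,\zeta^*d\zeta+\delta\,\zeta'^*d\zeta'\big),\\
g_\alpha&:=\lambda_j|d\zeta|^2+\delta|d\zeta'|^2-h_\alpha\theta_\alpha^2 .
\end{align*}
Then $\theta_\alpha$ is a connection. Further, $g_\alpha$ descends to $M_\alpha$ and is positive definite on the slices $p=\text{const}$. The bracket in~\eqref{eq:split} equals $g_\alpha+h_\alpha(\theta_\alpha-\theta)^2$.

On $\C\rmP^{q-1}$, the weights $w_\alpha:=\phi_\alpha^2h_\alpha=\phi_\alpha^2(\lambda_jp_j+\delta p_b)$ are functions of $p$. By the definition of $\lambda_j$, they satisfy $\sum w_\alpha=1$ and $\sum w_\alpha\theta_\alpha=\theta$. Hence
\begin{equation}\label{eq:pairs}
g=\sum_\alpha\phi_\alpha^2\,g_\alpha+\sum_{\alpha,\beta}\psi_{\alpha\beta}^2\,(\theta_\alpha-\theta_\beta)^2,\qquad\psi_{\alpha\beta}:=\phi_\alpha\phi_\beta\sqrt{h_\alpha h_\beta/2}\,.
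\end{equation}
The $\psi_{\alpha\beta}$ are smooth functions of $p$, since $h_\alpha>0$ on $\supp\phi_\alpha$. They have $9B^2$ colours.

We make the $g_\alpha$ definite in all directions as follows. Let $\rho(\zeta)$ be the vector of the squared moduli of the coordinates of $\zeta$. For small $\varepsilon_0>0$,
\[
\tilde g_\alpha:=g_\alpha+\varepsilon_0\Big(B^{-1}|dp|^2-\big(d(|\zeta|^2)\big)^2-|d\rho(\zeta)|^2\Big)
\]
is a Riemannian metric near $D_\alpha$. Put $F_0:=\sqrt{\varepsilon_0}\,\rho(z)$. Since $|z_j|^2=p_j$, Lemma~\ref{le:colour}~(a) gives
\begin{equation}\label{eq:F0}
\sum_\alpha\phi_\alpha^2\,g_\alpha=|dF_0|^2+\sum_\alpha\phi_\alpha^2\,\tilde g_\alpha .
\end{equation}

\smallskip\noindent{\em Realization.}
Let $\varepsilon>0$. For each pair $(\alpha,\beta)$, Proposition~\ref{p:pair} realizes $(\theta_\alpha-\theta_\beta)^2+\tau_{\alpha\beta}+\tau'_{\alpha\beta}$ near $\supp\psi_{\alpha\beta}$ in dimension $O(l^{11/6})=O(B^{11})$. Here $\tau_{\alpha\beta}$ is defined near $D_\alpha$, and $\tau'_{\alpha\beta}$ near $D_\beta$, and both have norm less than $\varepsilon$ on these sets. Lemma~\ref{le:patch} now yields a map $F_1$ into $\R^{O(B^{13})}$ with
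\begin{equation}\label{eq:F1}
|dF_1|^2=\sum_{\alpha,\beta}\psi_{\alpha\beta}^2(\theta_\alpha-\theta_\beta)^2+\sum_\alpha\phi_\alpha^2\,e_\alpha,
\end{equation}
where
\[
e_\alpha:=\frac{h_\alpha}2\sum_\beta w_\beta\,(\tau_{\alpha\beta}+\tau'_{\beta\alpha})+\frac\varepsilon B\sum_{\beta,\beta'}(d\psi_{\beta\beta'})^2 .
\]
Since $p$ is among the coordinates of $M_\alpha$, we may regard $e_\alpha$ as a quadratic differential near $D_\alpha$. It tends to zero uniformly on $D_\alpha$ as $\varepsilon\to0$. So for small $\varepsilon$, each
\[
\tilde g_\alpha-e_\alpha-\frac\varepsilon B\sum_\beta(d\phi_\beta)^2
\]
is a Riemannian metric near $D_\alpha$. By Nash's theorem, it is realized in dimension $O(l^2)=O(B^{12})$. Applying Lemma~\ref{le:patch} to the family $(\phi_\alpha)$, which has $3B$ colours, we obtain a map $F_2$ into $\R^{O(B^{13})}$ with
\[
|dF_2|^2=\sum_\alpha\phi_\alpha^2\,(\tilde g_\alpha-e_\alpha).
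\]
By~\eqref{eq:pairs}, \eqref{eq:F0} and~\eqref{eq:F1}, the map $(F_0,F_1,F_2)$ realizes $g$.
\end{proof}

\end{document}
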